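# Differentially Private Subgraph Counting with Nearly Optimal Error for Every Workload

Claude

*Autonomous unpublished manuscript*

**Abstract.** The optimal error of a workload of linear queries under differential privacy is governed, up to logarithmic factors, by the factorization norm $\gamma_2$ of its matrix. Subgraph counts are nonlinear and fall outside this theory. We extend the characterization to every workload of polynomial queries of bounded degree, and hence to every family of subgraph counts with patterns of bounded size. For constant privacy parameters, the optimal worst-case error is, up to polylogarithmic factors, the largest $\gamma_2$ norm of a Jacobian of the workload. One algorithm, which solves a constant number of semidefinite programs, attains this error. It is also nearly optimal on every random graph with independent edges whose probabilities are bounded away from $0$ and $1$. The main step is a tensor decomposition that makes factorizations along overlapping sets of variables compatible. For range subgraph counting, the result determines the optimal error for each attribute assignment and query set, up to a polylogarithmic factor whose exponent does not depend on the dimension.

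## 1 Introduction

Counts of small subgraphs are among the most common summaries of a network. For a graph $G$ on $n$ vertices and a pattern $H$, let $f_H(G)$ be the number of copies of $H$ in $G$. An analyst rarely needs only one such number. Chen, Bai and Peng (2026) introduced *differentially private range subgraph counting* (DPRSC). Vertices carry public attributes in $\mathbb R^d$, each axis-parallel box $q$ selects a vertex set $V_q$, and the task is to estimate $f_H(G[V_q])$ for all $q$ in a query set $Q$. Other natural workloads ask for the triangles at each vertex, the triangles crossing each cut in a list, or the common neighbors of each pair.

Each of these queries is a low-degree polynomial in the edge indicators. We study all such workloads at once.

**Definition 1.1 (Polynomial workload).** A *workload of degree $r$* is a map $f:\{0,1\}^N\to\mathbb R^k$ whose coordinates $f_q$ are multilinear polynomials of degree at most $r$. The same polynomials define $f$ on $\mathbb R^N$.

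DPRSC is the case $N=\binom n2$, $k=|Q|$ and $r=|E(H)|$. The definition also covers counting queries over joins of boundedly many relations, with one bit per possible tuple.

**Differential privacy perspective.** Inputs $x,x'$ are *neighbors* if they differ in one bit. For graphs this gives edge privacy.

**Definition 1.2 (DP; Dwork et al., 2006).** An algorithm $\mathcal A$ is $(\varepsilon,\delta)$-DP if $\Pr[\mathcal A(x)\in O]\le e^\varepsilon\Pr[\mathcal A(x')\in O]+\delta$ for all neighbors $x,x'$ and all measurable $O$.

We measure accuracy by
$$\operatorname{err}_{\mathcal A}(x)=\big(\mathbb E\,\|\mathcal A(x)-f(x)\|_\infty^2\big)^{1/2}.$$

For a linear workload $f(x)=Mx$, the optimal error is determined up to logarithmic factors by
$$\gamma_2(M)=\min\Big\{\max_q\|a_q\|_2\cdot\max_i\|b_i\|_2\ :\ M_{qi}=\langle a_q,b_i\rangle\text{ for all }q,i\Big\},$$
or equivalently by the hereditary discrepancy of $M$ (Muthukrishnan and Nikolov, 2012; Nikolov, Talwar and Zhang, 2013; Matoušek, Nikolov and Talwar, 2020; Edmonds, Nikolov and Ullman, 2020).

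To our knowledge, no such characterization was available even for $r=2$. Chen et al. identify nonlinearity as an obstacle to using the linear theory. Their lower bounds apply to specially constructed attributes, and the gap to their upper bounds grows with $d$.

### 1.1 Our contribution

Let $J(x)\in\mathbb R^{k\times N}$ be the Jacobian of $f$:
$$J(x)_{qi}=f_q(x^{i\to1})-f_q(x^{i\to0}).$$
In DPRSC, $J(G)_{qe}$ counts the copies of $H$ in $(G+e)[V_q]$ that use $e$. Define
$$\Gamma_f=\max_{x\in\{0,1\}^N}\gamma_2(J(x)),\qquad \widetilde\Gamma_f(x)=\Big(\mathbb E_s\,\gamma_2(J(x+s))^2\Big)^{1/2},$$
where $s$ is uniform in $\{\pm1\}^N$. For a single query, $\Gamma_f$ is the global sensitivity $\mathrm{GS}_f$, and $\widetilde\Gamma_f(x)$ is the local sensitivity at a perturbed input.

Throughout, $\ell=\ln(3kN)$, and $O_r,\Omega_r$ hide factors that depend only on $r$.

**Upper bound.** Our main result is the following.

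**Theorem 1.3.** *For every workload $f$ of degree $r$, every $\varepsilon\in(0,1]$ and every $\delta\in(0,\frac12]$, there is an $(\varepsilon,\delta)$-DP algorithm $\mathcal A$ such that, for all $x\in\{0,1\}^N$,*
$$\operatorname{err}_{\mathcal A}(x)=O_r\!\left(\frac{\ell^{5r^2}\ln^{r^2/2}(2/\delta)}{\varepsilon^r}\right)\cdot\widetilde\Gamma_f(x).$$
*Moreover, $\widetilde\Gamma_f(x)=O_r(\Gamma_f)$.*

The algorithm never computes $\Gamma_f$. Apart from linear algebra, it solves $O_r(1)$ semidefinite programs of size $(kN^r)^{O(1)}$, each within a factor of two. We assume exact real arithmetic.

**Lower bound.** Write $x\sim p$ when the bits of $x$ are independent with means $p_i$.

**Theorem 1.4.** *Let $\mathcal A$ be an $(\varepsilon,\delta)$-DP algorithm for a workload $f$ of degree $r$, where $\delta<1$. Put $\omega=e^{-\varepsilon}(1-\delta)$.*

1. *We have $\max_x\operatorname{err}_{\mathcal A}(x)=\Omega_r(\omega\Gamma_f)$. Also, if on every input $\|\mathcal A(x)-f(x)\|_\infty\le\eta$ with probability at least $1-\omega/4$, then $\eta=\Omega_r(\omega\Gamma_f)$.*
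2. *For every $\kappa\in(0,\frac12]$ and $p\in[\kappa,1-\kappa]^N$,*
$$\big(\mathbb E_{x\sim p}\operatorname{err}_{\mathcal A}(x)^2\big)^{1/2}=\Omega_r(\omega\kappa^r)\cdot\big(\mathbb E_{x\sim p}\widetilde\Gamma_f(x)^2\big)^{1/2}.$$

The norm $\gamma_2(M)$ and the hereditary discrepancy of a matrix with $k$ rows agree within a factor $O(\log 2k)$ (Matoušek et al., 2020). We therefore obtain a characterization.

**Corollary 1.5.** *Fix $r$, $\varepsilon\in(0,1]$ and $\delta\in(0,\frac12]$. Up to factors polynomial in $\log(kN)$, the optimal worst-case error of every workload of degree $r$ is $\Gamma_f$, or equivalently $\max_x\operatorname{herdisc}(J(x))$.*

Thus a polynomial workload is essentially no harder than its hardest linearization, although the algorithm does not know which linearization applies. The same conclusion holds when $\delta$ is inverse polynomial in $N$.

Part 2 of Theorem 1.4 says more. On any stochastic block model with edge probabilities bounded away from $0$ and $1$, our algorithm nearly matches the best private algorithm designed for that model.

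**Other extensions.** When $d=\Theta(\log n)$, the bounds of Chen et al. place the worst-case error of DPRSC between $n^{\Omega(1)}\mathrm{GS}_{f_H}$ and $\widetilde O(n)\mathrm{GS}_{f_H}$. In Appendix E we show that the exponent is the same for every pattern. It is exactly twice the discrepancy exponent of points with respect to orthants.

### 1.2 Technical overview

The difficulty is that $\Gamma_f$ provides a different factorization at every input. Fix vertices $u,v$ and consider the triangle queries $f_w=x_{uv}x_{uw}x_{vw}$. Every row of every Jacobian has at most three nonzero entries, so $\Gamma_f\le\sqrt3$. Yet the column of the edge $uv$ can be any vector in $\{0,1\}^{n-2}$. Gaussian output noise with a covariance fixed in advance therefore has error $\Omega(\sqrt n)$. Choosing the covariance from the input can itself violate privacy. Perturbing each edge independently handles this example, but has error $\Omega(n)$ on the total edge count.

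**Passing to Gaussian inputs.** We publish $r$ independent noisy copies $\tilde x_v=x+\sigma\xi_v$ and expand $f(x)$ around them. Each term is a multilinear map $T$ with public coefficients, evaluated at some of the hidden Gaussian vectors $\xi_v$. Those vectors are independent of the coefficients. It now suffices to control sensitivity at a random point.

**Making factorizations compatible.** Fix one argument $u$ of $T$. The matrix Khintchine inequality splits $T$ into pieces, each of which factors through a statistic that is insensitive to $\xi_u$. Different arguments give different decompositions, whose statistics involve overlapping groups of arguments. We need a single decomposition that works for all of them. We obtain it by removing large singular values one group at a time, from small groups to large ones. This order ensures that each removal barely disturbs the other decompositions (Lemmas 3.3 and 3.4).

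**Reducing the degree.** We publish each statistic with Gaussian noise and substitute the published value. What remains has fewer hidden arguments and still has small Jacobians, so we recurse.

For the lower bound, we read a factorization of an averaged Jacobian directly from the algorithm. The row vectors are its errors. The column vectors come from the overlap of its output distributions on neighboring inputs.

Appendix B discusses other related work and the origins of these techniques.

## 2 Preliminaries

We write $\|\cdot\|_F$, $\|\cdot\|_*$ and $\|\cdot\|_{\rm op}$ for the Frobenius, nuclear and operator norms. For a real random variable, $\|Z\|_{L_p}=(\mathbb E|Z|^p)^{1/p}$.

**The factorization norm.** The function $\gamma_2$ is a norm, and the vectors in its definition may lie in any Hilbert space. It does not increase on passing to a submatrix, and it is at most the largest Euclidean norm of a row. An $m\times m'$ matrix satisfies
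$$\|M\|_*\le\sqrt{mm'}\,\gamma_2(M).\tag{1}$$

**Multilinearity.** The entries of $J$ are multilinear polynomials of degree less than $r$. Hence, if $z$ has independent coordinates,
$$\mathbb E\,J(z)=J(\mathbb Ez).\tag{2}$$
Lagrange interpolation gives the next fact.

**Fact 2.1.** *Let $\Phi$ be a polynomial of degree less than $r$ in one real variable, with coefficients in a normed space, and let $0<\tau\le1$. Then $\Phi(1)$ and every coefficient of $\Phi$ have norm $O_r(\tau^{1-r})\max_{0\le t\le\tau}\|\Phi(t)\|$.*

### 2.1 Tensors and their flattenings

Let $S\subseteq[r]$, and let $E_0$ and $E_v$ ($v\in S$) be Euclidean coordinate spaces. Write $E_A=\bigotimes_{v\in A}E_v$. A *tensor on $S$* is an element $T\in E_{S\cup\{0\}}$. We also view it as a multilinear map $T(z_S)\in E_0$ with one argument $z_v\in E_v$ for each $v\in S$. Unless stated otherwise, $E_0=\mathbb R^k$ and $E_v=\mathbb R^N$.

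For $A\subseteq S\cup\{0\}$ with complement $\bar A$, the *flattening* $T_{[A]}$ is $T$ arranged as a matrix with rows indexed by the modes in $A$ and columns by those in $\bar A$. Put
$$\|T\|_{*,A}=\|T_{[A]}\|_*,\qquad\|T\|_{{\rm op},A}=\|T_{[A]}\|_{\rm op}.$$
These norms are dual to each other. Both are unchanged when $A$ is replaced by $\bar A$. For $u\in S$, define
$$\|T\|_{(u)}=\min\Big\{\sum_{B:\,u\in B\subseteq S}\|T^B\|_{*,B}\ :\ \sum_BT^B=T\Big\}.$$
Its dual norm is $\max_{u\in B\subseteq S}\|\cdot\|_{{\rm op},B}$, and $\|T\|_F\le\|T\|_{(u)}$.

An operator $P$ on $E_A$ acts on tensors as $P\otimes I$. For $B\subseteq A$, its *partial trace* $P_{|B}$ is the operator on $E_B$ given by
$$\langle y,P_{|B}\,y'\rangle=\sum_j\langle y\otimes e_j,P(y'\otimes e_j)\rangle,$$
where $(e_j)$ is an orthonormal basis of $E_{A\setminus B}$. Partial traces preserve the semidefinite order, and
$$\big(T_{[A]}T_{[A]}^\top\big)_{|B}=T_{[B]}T_{[B]}^\top.\tag{3}$$

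Finally, let $J_u^T$ be the random matrix obtained by substituting independent standard Gaussian vectors for all arguments of $T$ except $u$. We use the norm
$$\Psi(T)=\Big(\sum_{u\in S}\mathbb E\,\gamma_2(J_u^T)^2\Big)^{1/2}.$$

## 3 The Upper Bound

We first prove the decomposition on which the algorithm rests, and then describe the algorithm.

### 3.1 The tensor decomposition

For nonempty $A\subseteq S$, an *$A$-factorization* of $T$ is a pair of multilinear maps $(L,R)$ with
$$T(z_S)=L\big(R(z_A),z_{S\setminus A}\big),$$
where $R$ takes values in some $\mathbb R^m$. This is the same as a matrix factorization of $T_{[A]}$. Let $L_q$ be the $q$-th output coordinate of $L$, and let $R_{v,i}$ be $R$ with argument $v$ set to $e_i$.

**Definition 3.1 (Plan).** A *plan* for $T$ consists of the following.

1. A decomposition $T=\sum_{\emptyset\ne A\subseteq S}T^A$, with an $A$-factorization $(L^A,R^A)$ of each $T^A$. This factorization *charges* every $v\in A$.
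2. For each $A$ and each $u\in S$, a decomposition $T^A=\sum_{B:\,u\in B\subseteq S}T^{A,u,B}$, with a $B$-factorization of each $T^{A,u,B}$. This factorization charges only $u$.

The *load* of a query $q$ is the sum of $\|L_q\|_F^2$ over all factorizations in the plan. The load of a pair $(v,i)$ is the sum of $\|R_{v,i}\|_F^2$ over those that charge $v$. The *value* of the plan is its largest load.

The first part lists the statistics to publish. The second certifies that each piece separately has small Jacobians, which is what permits recursion.

Minimizing the value is a semidefinite program. Represent each factorization by its Gram matrix. The off-diagonal block is the flattening being factored, and the loads are sums of diagonal entries.

**Proposition 3.2.** *Every tensor $T$ on a nonempty $S\subseteq[r]$ has a plan of value $O_r(\ell^{3r})\Psi(T)$.*

The core of the proof consists of the next two lemmas. Appendix D.1 derives the proposition from them.

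Call an orthogonal projector $P$ on $E_A$ *$\theta$-spread* if $P_{|B}\preceq\theta^2I$ for every nonempty proper subset $B$ of $A$. Say that $B$ *splits* $A$ if both $A\cap B$ and $A\setminus B$ are nonempty.

**Lemma 3.3 (Uncrossing).** *Let $A\subseteq S$, and let $P$ be a $\theta$-spread projector on $E_A$ with $\theta\le1$. For every tensor $Y$ on $S$ and every $B\subseteq S\cup\{0\}$ that splits $A$,*
$$\text{(a)}\ \ \|PY\|_{*,B\cup A}\le\theta\|Y\|_{*,B},\qquad\text{(b)}\ \ \|PY\|_{{\rm op},B}\le\theta\|Y\|_{{\rm op},B\setminus A}.$$
*Moreover, for every $Y$ and every $u\in S$,*
$$\text{(c)}\ \ \|PY\|_{(u)}\le\|Y\|_{(u)},\qquad\|Y-PY\|_{(u)}\le(1+\theta)\|Y\|_{(u)}.$$

*Proof.* (a) By the singular value decomposition, it suffices to treat $Y=y\otimes y'$ with unit vectors $y\in E_B$ and $y'\in E_{\bar B}$. View $y'$ as a matrix whose rows are indexed by the modes in $A\setminus B$. Define $M:E_{A\setminus B}\to E_{B\cup A}$ by $Mz=P(y\otimes z)$. Then $(PY)_{[B\cup A]}=My'$, and
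$$\|M\|_F^2=\big\langle y,(P_{|A\cap B}\otimes I)\,y\big\rangle\le\theta^2.$$
Hence $\|My'\|_*\le\|M\|_F\|y'\|_F\le\theta$.

(b) The set $\bar B$ also splits $A$, and the complement of $\bar B\cup A$ is $B\setminus A$. So (a) gives $\|PZ\|_{*,B\setminus A}\le\theta\|Z\|_{*,B}$ for every $Z$. Since $\langle PY,Z\rangle=\langle Y,PZ\rangle$, the claim follows by duality.

(c) Take a decomposition $Y=\sum_{B\ni u}Y^B$ attaining $\|Y\|_{(u)}$. If $B$ does not split $A$, then $P$ and $I-P$ act on one side of the flattening along $B$. Neither increases $\|Y^B\|_{*,B}$. If $B$ splits $A$, assign $PY^B$ to the set $B\cup A$, which contains $u$. By (a), this costs at most $\theta\|Y^B\|_{*,B}$. Summing over $B$ gives both inequalities. ∎

**Lemma 3.4 (Simultaneous decomposition).** *Let $X$ be a tensor on a nonempty $S\subseteq[r]$, with arbitrary dimensions $n_v=\dim E_v$, and put $n_*=\min_{v\in S}n_v$. Suppose that $\|X\|_{(u)}\le a\sqrt{n_u}$ for all $u\in S$. Then $X=\sum_{\emptyset\ne A\subseteq S}X^A$, where for all $A$ and $u$,*
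$$\|X^A\|_{*,A}\le\Lambda a\sqrt{n_*},\qquad\|X^A\|_{(u)}\le\Lambda a\sqrt{n_u},\qquad\Lambda=O_r(\log^r(2n_*)).$$

*Proof.* Assume $a>0$, and choose $u_*\in S$ with $n_{u_*}=n_*$. Put
$$b=a\sqrt{n_*},\qquad t_*=\lceil\log_4n_*\rceil,\qquad K=2^{r+1}(t_*+1).$$
Start with $Y=X$ and all $X^A=0$. Perform sweeps $t=0,\dots,t_*-1$. Sweep $t$ uses the thresholds
$$\tau_A=\frac b{24}\,4^{-t}K^{|A|-r}$$
and visits the nonempty sets $A\subseteq S$ in order of nondecreasing size. At a visit to $A$, let $P$ project onto the left singular vectors of $Y_{[A]}$ whose singular values exceed $\tau_A$. Add $PY$ to $X^A$ and replace $Y$ by $Y-PY$.

*Step 1: the projectors are spread.* We show by induction within a sweep that every projector is $(2/K)$-spread, and that every set $B$ already visited satisfies
$$\|Y\|_{{\rm op},B}\le2\tau_B.\tag{4}$$
When $A$ is visited, each nonempty proper subset $B$ of $A$ has already been visited. Since $\tau_A^2P\preceq Y_{[A]}Y_{[A]}^\top$, equations (3) and (4) give
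$$P_{|B}\preceq(2\tau_B/\tau_A)^2I\preceq(2/K)^2I.$$

Now let $B$ be any set visited before $A$ in this sweep, so that $|B|\le|A|$. There are three cases.

- If $B\subset A$, the update decreases $Y_{[A]}Y_{[A]}^\top$ in the semidefinite order, because $P$ is one of its spectral projectors. By (3), $\|Y\|_{{\rm op},B}$ does not increase.
- If $B\cap A=\emptyset$, the update multiplies $Y_{[B]}$ on the right by a projector. Again the norm does not increase.
- Otherwise $B$ splits $A$, and $B\setminus A$ is a nonempty set smaller than $B$. By Lemma 3.3(b) and (4), the norm increases by at most $(2/K)\cdot2\tau_{B\setminus A}\le4\tau_B/K^2$.

Immediately after the visit to $B$, its norm is at most $\tau_B$. Fewer than $2^r$ visits follow in the sweep, and $4\cdot2^r\le K^2$. This proves (4).

*Step 2: the norms $\|\cdot\|_{(u)}$ stay bounded.* There are at most $2^rt_*$ updates in total, and $(1+2/K)^{2^rt_*}<3$. By Lemma 3.3(c), at all times and for all $u$,
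$$\|Y\|_{(u)}\le3a\sqrt{n_u},\qquad\|PY\|_{(u)}\le3a\sqrt{n_u}.\tag{5}$$

*Step 3: the remainder shrinks.* Initially $\|Y\|_F\le\|X\|_{(u_*)}\le b$. At the end of sweep $t$, duality together with (4) and (5) gives
$$\|Y\|_F^2\le\|Y\|_{(u_*)}\max_{u_*\in B\subseteq S}\|Y\|_{{\rm op},B}\le3b\cdot\frac{b}{12}\,4^{-t}=b^24^{-t-1}.$$
Updates never increase the Frobenius norm. Hence $\|Y\|_F^2\le b^24^{-t}$ throughout sweep $t$.

*Step 4: the pieces are small.* All nonzero singular values of $(PY)_{[A]}$ exceed $\tau_A$, so
$$\|PY\|_{*,A}\le\|Y\|_F^2/\tau_A\le24K^{r-1}b.$$
The final remainder has $\|Y\|_F\le b2^{-t_*}\le a$, and therefore $\|Y\|_{*,\{u_*\}}\le a\sqrt{n_*}$. Add it to $X^{\{u_*\}}$. Each $X^A$ is now a sum of at most $t_*+1$ pieces. With (5), this proves the lemma for $\Lambda=24K^{r-1}(t_*+1)$. ∎

### 3.2 The algorithm

**Releasing a tensor.** Algorithm 1 estimates $T(\xi_S)$ for a public tensor $T$ and hidden vectors $\xi_v$. It reads the hidden vectors only in line 3.

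> **Algorithm 1: Release$(T,S)$**
>
> 1. If $S=\emptyset$, return the vector $T$. If $T=0$, return $0$.
> 2. From $T$ alone, compute a plan whose value $\nu$ is at most twice the optimum.
> 3. For each nonempty $A\subseteq S$, draw a fresh standard Gaussian vector $\zeta_A$ and publish $w_A=\nu^{-1/2}R^A(\xi_A)+\zeta_A$.
> 4. Let $T'_A=\nu^{1/2}L^A(w_A,\cdot)$, a tensor on $S\setminus A$.
> 5. Return $\sum_A\text{Release}(T'_A,S\setminus A)$.

**Releasing a workload.** Let $F:(\mathbb R^N)^r\to\mathbb R^k$ be the *polar form* of $f$. This is the unique symmetric map that is affine in each argument and satisfies $F(x,\dots,x)=f(x)$. Let $D_SF$ be its mixed derivative in the arguments in $S$. Since $F$ is affine in each argument, $D_SF$ is a tensor on $S$ that depends only on the arguments outside $S$.

> **Algorithm 2: PolyRelease$(f,x,\varepsilon,\delta)$**
>
> 1. Set $\sigma=C_r\ln^{r/2}(2/\delta)/\varepsilon$, for a sufficiently large $C_r\ge1$.
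> 2. Draw independent $\xi_1,\dots,\xi_r\sim\mathcal N(0,I_N)$ and publish $\tilde x_v=x+\sigma\xi_v$.
> 3. For each $S\subseteq[r]$, set $T_S=(-\sigma)^{|S|}D_SF(\tilde x_{[r]\setminus S})$.
> 4. Return $\sum_{S\subseteq[r]}\text{Release}(T_S,S)$.

Expanding $F(\tilde x_1-\sigma\xi_1,\dots,\tilde x_r-\sigma\xi_r)$ gives the identity
$$f(x)=\sum_{S\subseteq[r]}T_S(\xi_S).\tag{6}$$

The analysis uses the following observation repeatedly.

**Fact 3.5.** *Fix the input $x$. In every call Release$(T,S)$, the tensor $T$ is independent of $\xi_S$.*

Indeed, by induction on the depth of the call, $T$ is a function of the vectors $\xi_v$ with $v\notin S$ and of noise drawn in ancestor calls.

Appendices D.2 and D.3 prove the privacy and utility of Algorithm 2, and with them Theorem 1.3.

## 4 The Lower Bound

### 4.1 The reduction

We turn a private algorithm into a factorization of a Jacobian. This step does not use the degree bound.

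**Lemma 4.1.** *Let $\mathcal A$ and $\omega$ be as in Theorem 1.4. For each input $x$, let $O_x$ be a set of outputs with $\Pr[\mathcal A(x)\in O_x]\ge1-\omega/4$. Let $y\in[\kappa,1-\kappa]^N$, draw $x\sim y$ and $o=\mathcal A(x)$, and put $U_q=(f_q(x)-o_q)\mathbf 1[o\in O_x]$. Then*
$$\gamma_2(J(y))\le\frac2{\kappa\omega}\max_q\|U_q\|_{L_2}.$$

*Proof.* Assume the right side is finite. Let $\mu_x$ be the density of $\mathcal A(x)$ with respect to a common dominating measure.

Fix $i$ and the other bits $x_{-i}$, and let $x^0,x^1$ be the two completions. Privacy gives $\int(\mu_{x^0}-e^\varepsilon\mu_{x^1})_+\le\delta$. Hence
$$\int\min(\mu_{x^0},\mu_{x^1})\ge e^{-\varepsilon}\int\min(\mu_{x^0},e^\varepsilon\mu_{x^1})\ge\omega.$$
Restricting the minimum to $O_{x^0}\cap O_{x^1}$ leaves mass at least $\omega/2$. Normalize this restriction to a probability density $\lambda=\lambda_{i,x_{-i}}$. Then $\lambda\le(2/\omega)\min(\mu_{x^0},\mu_{x^1})$.

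Define
$$W_i=\Big(\frac{x_i}{y_i}-\frac{1-x_i}{1-y_i}\Big)\frac{\lambda_{i,x_{-i}}(o)}{\mu_x(o)}.$$
Almost surely $|W_i|\le2/(\kappa\omega)$. Moreover,
$$\mathbb E[U_qW_i\mid x_{-i}]=\int\big(f_q(x^1)-o_q\big)\lambda-\int\big(f_q(x^0)-o_q\big)\lambda=J(x)_{qi}.$$
By (2), $\mathbb E[U_qW_i]=J(y)_{qi}$. This is the required factorization through $L_2$. ∎

### 4.2 The analysis

*Proof of Theorem 1.4.* For part 1, fix $x\in\{0,1\}^N$ and put $y_t=\frac12\mathbf 1+t(x-\frac12\mathbf 1)$. For $0\le t\le\frac12$, this point lies in $[\frac14,\frac34]^N$. Lemma 4.1 with every $O_x$ equal to $\mathbb R^k$ gives
$$\gamma_2(J(y_t))\le\frac8\omega\max_{x'}\operatorname{err}_{\mathcal A}(x').$$
Taking instead the sets of $\eta$-accurate outputs gives $\gamma_2(J(y_t))\le8\eta/\omega$. In either case, Fact 2.1 extends the bound to $y_1=x$ at the cost of a factor $O_r(1)$.

For part 2, draw $x'\sim p$ and independent uniform signs $s$, and put $y_t=p+t(x'+s-p)$. For $0\le t\le\kappa/4$, this point lies in $[\kappa/2,1-\kappa/2]^N$. Its coordinates are independent with means $p_i$. Drawing $y_t$ and then $x\sim y_t$ therefore produces $x\sim p$.

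Apply Lemma 4.1 conditionally on $y_t$, with every $O_x$ equal to $\mathbb R^k$. Squaring and averaging gives
$$\|\gamma_2(J(y_t))\|_{L_2}\le\frac4{\kappa\omega}\big(\mathbb E_{x\sim p}\operatorname{err}_{\mathcal A}(x)^2\big)^{1/2}.$$
Now apply Fact 2.1 in the space of random matrices with norm $\|\gamma_2(\cdot)\|_{L_2}$. The bound extends to $t=1$ at the cost of a factor $O_r(\kappa^{1-r})$. At $t=1$, the left side is $(\mathbb E_{x'\sim p}\widetilde\Gamma_f(x')^2)^{1/2}$. ∎

## 5 Conclusion

For constant privacy parameters, the largest factorization norm of a Jacobian determines the optimal error of every bounded-degree workload, up to polylogarithmic factors. Some logarithmic loss is unavoidable. Prefix sums have $\Gamma_f=\Theta(\log N)$ but require error $\Omega(\log^{3/2}N)$ for small constant $\delta$ (Bairaktari, Dahl and Larsen, 2026). A degree restriction is also needed. Parity queries can be answered with error $1$ without reading the input, while $N$ of them can have $\Gamma_f=\Omega(\sqrt N)$.

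The result has three limitations.

- The loss is polynomial in $\log k$, so the characterization is not tight for exponentially many queries.
- We do not determine the optimal dependence on $\varepsilon$ and $\delta$.
- Optimality holds in the worst case and on dense product distributions, but not on every sparse graph. For one triangle count on the empty graph, $\widetilde\Gamma_f=\Omega(\sqrt n)$. Algorithms based on local sensitivity, including that of Chen et al., do better there.

A characterization for all workloads on graphs of bounded degree is a natural next question.

## A Overview of the Appendix

Appendix B discusses related work, and Appendix C states the Gaussian inequalities we use. Appendix D completes the proof of Theorem 1.3. Appendix E treats DPRSC in logarithmic dimension.

## B Other Related Work

**DP subgraph counting.** Nissim et al. (2007) and Karwa et al. (2011) calibrate noise for individual counts to variants of local sensitivity. Dong et al. (2023) and Ghazi et al. (2023) answer many join queries together, with guarantees in terms of sensitivities and size parameters. Eliáš et al. (2020) and Peng and Xu (2025) prove bounds for the specific workloads of cuts and triangle-motif cuts. Publishing a noisy graph and then asking further queries that depend on it is an idea from the local model (Imola et al., 2021; see also Chen and Peng, 2026).

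**DP linear queries.** For $|S|=1$, Algorithm 1 is the factorization mechanism (Li et al., 2010; Nikolov et al., 2013; Edmonds et al., 2020). The use of dual weights on queries and coordinates in Appendix D.1 follows the linear theory. For prefix sums, the exact logarithmic factors are now known (Bairaktari et al., 2026; Harrison and Leeman, 2026).

**DP lower bounds.** Kasiviswanathan et al. (2013) attack nonlinear releases by reducing them to linear ones. Chen et al. (2026) do so for DPRSC using a clique gadget and discrepancy. Lemma 4.1 combines the overlap argument of Assouad's lemma with a Cramér–Rao type identity.

**Tensor decompositions.** Lemma C.3 below is a weak form of the noncommutative Khintchine inequality for chaos (Lust-Piquard and Pisier, 1991; Haagerup and Pisier, 1993). Repeatedly extracting large singular values is also the basis of the regularity lemmas for Gaussian polynomials of Kane (2012) and De and Servedio (2014). Controlling overlapping marginals at once is the simultaneous smoothing problem of Drescher and Fawzi (2013), and Lemma 3.3 is related to the operator form of weak monotonicity (Lin et al., 2023). The additional feature we need is that every piece retains the bounds on all the norms $\|\cdot\|_{(u)}$.

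## C Supplementary Tools

**Fact C.1 (Hypercontractivity; Janson, 1997, Chapter 5).** *If $Z$ is a Euclidean-valued polynomial of degree at most $j\le r$ in independent standard Gaussians, then $\big\|\|Z\|_2\big\|_{L_p}\le p^{j/2}\big\|\|Z\|_2\big\|_{L_2}$ for $p\ge2$.*

The vector case follows from the scalar case by Minkowski's inequality. Taking $p$ of order $\log(2m)$ shows that any $m$ such polynomials satisfy
$$\Big\|\max_{a\le m}\|Z_a\|_2\Big\|_{L_2}=O_r\big(\log^{j/2}(2m)\big)\max_a\big\|\|Z_a\|_2\big\|_{L_2}.\tag{7}$$
For a multilinear map evaluated at independent standard Gaussian vectors, $\big\|\|Z\|_2\big\|_{L_2}$ is the Frobenius norm of its coefficients.

**Fact C.2 (Tropp, 2012, Theorem 1.5).** *Let $M_i$ be $m\times m'$ matrices, let $g_i$ be independent standard Gaussians, and put $v=\max\{\|\sum M_iM_i^\top\|_{\rm op},\|\sum M_i^\top M_i\|_{\rm op}\}$. Then*
$$\Pr\Big[\Big\|\sum g_iM_i\Big\|_{\rm op}\ge t\Big]\le(m+m')e^{-t^2/2v}.$$

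Integrating gives $\mathbb E\|\sum g_iM_i\|_{\rm op}^2=O(v\log(m+m'))$.

**Lemma C.3.** *Let $X$ be a tensor on $S\subseteq[r]$ with $\dim E_0\le k$ and $\dim E_v\le N$. For every $u\in S$,*
$$\|X\|_{(u)}=O_r(\ell^{(r-1)/2})\,\big\|\|J_u^X\|_*\big\|_{L_2}.$$

*Proof.* By duality, choose $Z$ with $\langle X,Z\rangle=\|X\|_{(u)}$ and $\|Z\|_{{\rm op},B}\le1$ whenever $u\in B\subseteq S$.

Apply Fact C.2 to $J_u^Z$, one Gaussian argument at a time. The two quantities in the definition of $v$ are the squared operator norms obtained by moving that argument's index to the columns or to the rows. After $|S|-1$ applications, only flattenings that separate mode $u$ from mode $0$ remain. Thus $\mathbb E\|J_u^Z\|_{\rm op}^2=O_r(\ell^{r-1})$. Finally,
$$\langle X,Z\rangle=\mathbb E\langle J_u^X,J_u^Z\rangle\le\mathbb E\big[\|J_u^X\|_*\|J_u^Z\|_{\rm op}\big],$$
and Cauchy–Schwarz completes the proof. ∎

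## D Deferred Proofs and Analysis from Section 3

### D.1 Proof of Proposition 3.2

Assume $T\ne0$.

**Reduction to weighted loads.** Plans for two tensors combine into a plan for their sum, by taking direct sums of the intermediate spaces. The loads add. Multiplying every $L$ and $R$ by $\sqrt t$ gives a plan for $tT$ and multiplies the loads by $t$. Hence the load vectors of plans for $T$ form a convex set.

By the separating hyperplane theorem, it suffices to prove the following. For every probability vector $\pi$ on the queries and the pairs $(v,i)$, some plan has $\pi$-average load $O_r(\ell^{3r})\Psi(T)$.

**Reduction to uniform weights.** Regard query $q$ as the pair $(0,q)$. Round $\pi_{v,i}+1/\dim E_v$ up to a power of two. In each mode, the rounded weights sum to at most $4$ and take $O(\ell)$ values. Group the indices of each mode by this value. Every index in a class $C$ then has $\pi$-weight at most $4/|C|$.

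The products of classes partition $T$ into $O_r(\ell^{r+1})$ subtensors. Let $X$ be one of them, with classes $C_v$ of sizes $n_v$.

**A plan for one subtensor.** The matrix $J_u^X$ is a submatrix of the conditional expectation of $J_u^T$ given the Gaussian coordinates in the classes $C_v$. Jensen's inequality and (1) give
$$\big\|\|J_u^X\|_*\big\|_{L_2}\le\sqrt{n_0n_u}\,\Psi(T).$$
By Lemma C.3, we may apply Lemma 3.4 with $a=O_r(\ell^{(r-1)/2})\sqrt{n_0}\,\Psi(T)$. Use its pieces $X^A$ for the first part of a plan. Use decompositions attaining $\|X^A\|_{(u)}$ for the second part.

Put $\rho=\Lambda a/\sqrt{n_0}$. Every flattening to be factored has nuclear norm at most $\rho\sqrt{n_0n'}$, where $n'=n_*$ in the first part and $n'=n_u$ in the second. In both cases $n'\le n_v$ for every charged $v$. The singular value decomposition gives factors with
$$\|L\|_F^2\le\rho n_0,\qquad\|R\|_F^2\le\rho n'.$$
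Their contribution to the $\pi$-average load is at most
$$\frac4{n_0}\|L\|_F^2+\sum_{v\text{ charged}}\frac4{n_v}\|R\|_F^2\le4(r+1)\rho.$$

A plan has $O_r(1)$ factorizations. Extend the plans by zeros and sum over the subtensors. The resulting average load is
$$O_r\big(\ell^{r+1}\cdot\ell^r\cdot\ell^{(r-1)/2}\big)\Psi(T)=O_r(\ell^{3r})\Psi(T).\qquad∎$$

### D.2 Proof of Theorem 1.3: Privacy

Let $x,x'$ differ in coordinate $i$. Consider the transcript consisting of the vectors $\tilde x_v/\sigma$, followed by all vectors $w_A$ in order of publication. It has $O_r(1)$ entries and determines the output.

Under either input, each entry is Gaussian with identity covariance, conditionally on the earlier entries. Here the hidden vectors are $\xi_v=(\tilde x_v-x)/\sigma$ under $x$ and $\xi'_v=\xi_v\pm e_i/\sigma$ under $x'$. The plans depend only on the earlier entries, so they agree under the two inputs.

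Let $\Delta_t$ be the conditional mean of entry $t$ under $x$ minus its conditional mean under $x'$. All probabilities below refer to a run on $x$.

**The shifts are small.** For the first $r$ entries, $\|\Delta_t\|_2=1/\sigma$. For a later entry,
$$\Delta_t=\nu^{-1/2}\big(R^A(\xi_A)-R^A(\xi'_A)\big).$$
Expanding by multilinearity gives fewer than $2^r$ terms. In each, a nonempty set of arguments is fixed to $\pm e_i/\sigma$. Its coefficients come from a slice $R^A_{v,i}$, whose Frobenius norm is at most $\nu^{1/2}$. By Fact 3.5, the remaining arguments are standard Gaussians independent of the plan.

Put $V=\sum_t\|\Delta_t\|_2^2$. Since $\sigma\ge1$, Fact C.1 gives
$$\|\sqrt V\|_{L_p}=O_r(p^{(r-1)/2}/\sigma)\qquad(p\ge2).$$
Let $\beta=\varepsilon/\sqrt{8\ln(2/\delta)}$. Apply Markov's inequality with $p=2\ln(2/\delta)$. For $C_r$ large enough, it gives $\Pr[V>\beta^2]\le\delta/2$.

**The privacy loss is small.** Let $g_t$ be the standard Gaussian noise in entry $t$, and put $Z=\sum_t\langle\Delta_t,g_t\rangle$. The log-likelihood ratio of the transcript is $Z+V/2$.

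Each $\Delta_t$ is determined by the earlier entries. Hence $\mathbb E\exp(\lambda Z-\lambda^2V/2)=1$ for every $\lambda$. Taking $\lambda=\varepsilon/(2\beta^2)$ yields
$$\Pr[Z>\varepsilon/2,\ V\le\beta^2]\le e^{-\varepsilon^2/8\beta^2}=\delta/2.$$
Since $\beta^2\le\varepsilon$, the log-likelihood ratio exceeds $\varepsilon$ with probability at most $\delta$. This holds for every ordered pair of neighbors, so Algorithm 2 is $(\varepsilon,\delta)$-DP. ∎

### D.3 Proof of Theorem 1.3: Utility

**Lemma D.1.** *For a fixed tensor $T$ on $S$ and independent standard Gaussian vectors $\xi_S$,*
$$\big\|\,\|\mathrm{Release}(T,S)-T(\xi_S)\|_\infty\big\|_{L_2}=O_r(\ell^{4r|S|})\Psi(T).$$

*Proof.* We use induction on $|S|$. If $S=\emptyset$ or $T=0$, there is no error. Otherwise $\nu=O_r(\ell^{3r})\Psi(T)$ by Proposition 3.2. Write
$$T'_A=T^A(\xi_A,\cdot)+Z_A,\qquad Z_A=\nu^{1/2}L^A(\zeta_A,\cdot).$$
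The error is the sum over $A$ of $Z_A(\xi_{S\setminus A})$ and of the error of the recursive call on $T'_A$.

*The added noise.* Since $\nu^{1/2}\|L^A_q\|_F\le\nu$, inequality (7) gives
$$\big\|\|Z_A(\xi_{S\setminus A})\|_\infty\big\|_{L_2}=O_r(\ell^{r/2})\nu.$$
Bounding $\gamma_2$ by the largest row norm and applying (7) to the rows likewise gives $\|\Psi(Z_A)\|_{L_2}=O_r(\ell^{r/2})\nu$.

*The remaining tensor.* Fix $u\in S$, and let $(L,R)$ be the factorization of $T^{A,u,B}$ in the plan. At Gaussian arguments $g$, the $(q,i)$ entry of its Jacobian in argument $u$ is
$$\big\langle L_q(\cdot,g_{S\setminus B}),\,R_{u,i}(g_{B\setminus\{u\}})\big\rangle.$$
The two families of vectors are independent, and their degrees sum to $|S|-1$. Each vector has coefficient norm at most $\nu^{1/2}$. By (7), the $\gamma_2$ norm of this Jacobian is $O_r(\ell^{r/2})\nu$ in $L_2$. Summing over $B$ and $u$ gives $\Psi(T^A)=O_r(\ell^{r/2})\nu$.

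By the definition of $\Psi$, we have $\|\Psi(T^A(\xi_A,\cdot))\|_{L_2}\le\Psi(T^A)$. Altogether,
$$\|\Psi(T'_A)\|_{L_2}=O_r(\ell^{4r})\Psi(T).$$
The tensor $T'_A$ is independent of $\xi_{S\setminus A}$. Apply the induction hypothesis conditionally on $T'_A$, and sum over $A$. ∎

It remains to compare $\Psi(T_S)$ with $\widetilde\Gamma_f(x)$. Write $f(x+z)=\sum_{j=0}^rf^{(j)}(z,\dots,z)$, where $f^{(j)}$ is a symmetric $j$-linear map depending on $x$.

**Lemma D.2.** *For $1\le j\le r$, we have $\Psi(f^{(j)})=O_r(\ell^{r/2})\widetilde\Gamma_f(x)$.*

*Proof.* Put $m=j-1$. The homogeneous part of degree $m$ of $z\mapsto J(x+z)$ is $J_m(z)=j\,f^{(j)}(\cdot,z,\dots,z)$.

First let $z$ have independent mean-zero coordinates in $[-1,1]$, and let $t\in[0,1]$. Given $z$, draw independent signs $s_i$ with means $tz_i$. Unconditionally, $s$ is uniform. By (2) and Jensen's inequality,
$$\|\gamma_2(J(x+tz))\|_{L_2}\le\widetilde\Gamma_f(x).$$
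Fact 2.1 then gives $\|\gamma_2(J_m(z))\|_{L_2}=O_r(\widetilde\Gamma_f(x))$.

Next let $g$ be a standard Gaussian vector. Condition on the absolute values of its coordinates, and apply this bound to $z=g/\|g\|_\infty$. By homogeneity,
$$\|\gamma_2(J_m(g))\|_{L_2}=O_r\big(\big\|\|g\|_\infty^m\big\|_{L_2}\big)\widetilde\Gamma_f(x)=O_r(\ell^{r/2})\widetilde\Gamma_f(x).$$

Finally, polarization with uniform signs $b_1,\dots,b_m$ gives
$$j\,f^{(j)}(\cdot,g_1,\dots,g_m)=\frac1{m!}\,\mathbb E_b\Big[b_1\cdots b_m\,J_m\Big(\sum_vb_vg_v\Big)\Big].$$
For independent standard Gaussian vectors $g_v$, the sum $\sum_vb_vg_v$ is distributed as $\sqrt m\,g$. The lemma follows from the triangle inequality and the symmetry of $f^{(j)}$. ∎

**Completing the proof.** By uniqueness of the polar form,
$$F(x+z_1,\dots,x+z_r)=\sum_{A\subseteq[r]}\binom r{|A|}^{-1}f^{(|A|)}(z_A).$$
Consequently,
$$T_S(z_S)=(-1)^{|S|}\sum_{A\supseteq S}\sigma^{|A|}\binom r{|A|}^{-1}f^{(|A|)}(z_S,\xi_{A\setminus S}).$$
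Lemma D.2 gives $\|\Psi(T_S)\|_{L_2}=O_r(\sigma^r\ell^{r/2})\widetilde\Gamma_f(x)$.

By Fact 3.5, Lemma D.1 applies conditionally on $T_S$. Summing over $S$ and using (6), we obtain
$$\operatorname{err}_{\mathcal A}(x)=O_r\big(\sigma^r\ell^{4r^2+r/2}\big)\widetilde\Gamma_f(x),$$
which implies the claimed bound.

For the last assertion of the theorem, (2) and convexity give $\gamma_2(J(y))\le\Gamma_f$ on $[0,1]^N$. For any signs $s$, the point $\frac12\mathbf 1+t(x+s-\frac12\mathbf 1)$ lies in this cube when $0\le t\le\frac13$. Fact 2.1 gives $\gamma_2(J(x+s))=O_r(\Gamma_f)$. ∎

## E Extensions

### E.1 Range subgraph counting in logarithmic dimension

Let $\gamma(m,d)$ be the largest $\gamma_2$ norm of the incidence matrix between the orthants $\{z:z\le b\}$ and at most $m$ points of $\mathbb R^d$.

**Theorem E.1.** *Fix $c>0$, $\varepsilon\in(0,1]$, $\delta\in(0,\frac12]$ and a connected pattern $H$ with $h\ge2$ vertices. Let $d=\lceil c\log_2n\rceil$. The limit*
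$$\phi(c)=\lim_{n\to\infty}\frac{\log\gamma(n,d)}{\log n}$$
*exists. The optimal worst-case error of DPRSC for all boxes, maximized over attribute assignments in $\mathbb R^d$, is*
$$n^{2\phi(c)+o(1)}\cdot\mathrm{GS}_{f_H}.$$

*Proof.* The norm $\gamma_2$ is multiplicative under Kronecker products (Lee, Shraibman and Špalek, 2008). Taking products of point sets gives
$$\gamma(mm',d+d')\ge\gamma(m,d)\,\gamma(m',d').$$
So the sequence $a_j=\log_2\gamma(\lfloor2^{j/c}\rfloor,j)$ is superadditive, and $0\le a_j\le j/(2c)$. By Fekete's lemma, $a_j/j$ has a limit, which we write as $\phi(c)/c$.

Splitting the points into $t$ groups shows that $\gamma(tm,j)\le t\,\gamma(m,j)$. Hence
$$\gamma(m,j)=m^{\phi(c)+o(1)}\quad\text{whenever }m=\Theta(2^{j/c}).\tag{8}$$
In particular, the stated limit exists.

Boxes induce at most $(n+1)^{2d}$ vertex sets, so $\ell=O(\log^2n)$. By Corollary 1.5, it suffices to estimate the largest possible $\Gamma_f$. Recall that $\mathrm{GS}_{f_H}=\Theta(n^{h-2})$.

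*Upper bound.* Fix a graph $G$. Each column of $J(G)$ is a sum of at most $\mathrm{GS}_{f_H}$ vectors $(\mathbf 1[B\subseteq q])_q$, where $B$ is the bounding box of a copy of $H$. Thus $J(G)$ is a sum of $\mathrm{GS}_{f_H}$ matrices, each of whose columns is zero or such a vector. Containment of boxes is a dominance relation in $\mathbb R^{2d}$, and each matrix has fewer than $n^2$ columns. By (8),
$$\Gamma_f\le\mathrm{GS}_{f_H}\cdot\gamma(n^2,2d)=n^{2\phi(c)+o(1)}\,\mathrm{GS}_{f_H}.$$

*Lower bound.* As in Chen et al., we place many vertices in the common intersection of the queries. Take a point set $\mathcal P\subset(0,\infty)^d$ attaining $\gamma(\lfloor n/3\rfloor,d)$, with incidence matrix $M$. Put one vertex at each point of $\mathcal P\cup(-\mathcal P)$ and all remaining vertices at the origin.

Restrict $J(K_n)$ to the boxes $[-b',b]$ with $b,b'\ge0$, and to the edges between $\mathcal P$ and $-\mathcal P$. The result is $M\otimes M$, with row $q$ multiplied by the number of copies of $H$ through one edge of a clique on $|V_q|$ vertices. Since $|V_q|\ge n/3$, every multiplier is $\Omega(\mathrm{GS}_{f_H})$. By (8),
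$$\Gamma_f=\Omega(\mathrm{GS}_{f_H})\cdot\gamma_2(M)^2=n^{2\phi(c)+o(1)}\,\mathrm{GS}_{f_H}.\qquad∎$$

The value of $\phi(c)$ is a question about points and orthants alone, and we do not compute it.
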